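\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Minimax Optimal Estimation of Every Additive Functional of a Quantum State or a Discrete Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of $\Tr\phi(\rho)=\sum_{i=1}^k\phi(p_i)$ from $n$ copies of a quantum state $\rho$ with eigenvalues $p_1,\dots,p_k$. We also treat the classical problem, in which the copies are samples from the distribution $(p_1,\dots,p_k)$. Explicit optimal rates are known for particular functions $\phi$ and, classically, for classes defined by conditions on derivatives. We determine the minimax error in both problems for every bounded Borel function $\phi$ and every $k\ge3$, up to universal constant factors in the accuracy and in $n$. The answer is a weighted maximum of the errors of best polynomial approximation of $\phi$ on explicit short intervals. One formula covers both problems. It is attained by a linear combination of unbiased estimators of power sums, with a correction for the largest eigenvalue.
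\end{abstract}

\section{Introduction}

Fix an integer $k\ge3$ and a bounded Borel function $\phi:[0,1]\to\mathbb R$. A density matrix $\rho$ on $\mathbb C^k$ with eigenvalues $p_1,\dots,p_k$ has the \emph{additive functional}
\[
\theta(\rho)=\Tr\phi(\rho)=\sum_{i=1}^k\phi(p_i).
\]
Entropies, power sums, smoothed ranks and distances to the maximally mixed state have this form. Subtracting an affine function from $\phi$ shifts $\theta$ by a known constant, so we assume throughout that
\[
\phi(0)=\phi(1)=0 .
\]

We consider two models. In the \emph{quantum model}, $\rho$ is arbitrary, and an estimator $\hat\theta$ is any measurement (POVM) on $\rho^{\otimes n}$ with real outcomes. In the \emph{classical model}, $\rho$ is known to be diagonal. An estimator is then a randomized function of $n$ i.i.d.\ samples from $P=(p_1,\dots,p_k)$. In each model, the quadratic minimax risk and the minimax accuracy are
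\[
R^*(n,k;\phi)=\inf_{\hat\theta}\sup_\rho\E\big(\hat\theta-\theta(\rho)\big)^2,\qquad
\eps^*(n,k;\phi)=\inf\Big\{\eps>0:\ \exists\hat\theta\ \forall\rho,\ \Pr\big(|\hat\theta-\theta(\rho)|>\eps\big)\le\tfrac13\Big\}.
\]
Markov's inequality gives $\eps^*\le\sqrt{3R^*}$. Our aim is to read both quantities off the function $\phi$.

\noindent{\bfseries Notations.}
We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ with a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Only in the two corollaries and their proofs may the constants depend on further parameters. The falling factorial is $(n)_j$, and $F[x_1,\dots,x_j]$ is a divided difference. For $x,y\in[0,1]$ we put
\[
w(y)=y+\tfrac1k,\qquad h(x,y)^2=(\sqrt x-\sqrt y)^2+(\sqrt{1-x}-\sqrt{1-y})^2 ,
\]
and we use the same formula for $w(y)$ when $y>1$.

\subsection{Related Work}

Best polynomial approximation and moment matching entered functional estimation through \cite{LNS,CL}. They give the classical minimax rates for Shannon entropy and power sums \cite{JVHW,WY}. Fukuchi and Sakuma \cite{FS} extended these rates to functions whose derivatives diverge at the origin like those of $p^\alpha$. They closed their paper by asking for a characterization that holds for arbitrary $\phi$, including non-differentiable functions.

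Several classical results go part of the way. Valiant and Valiant \cite{VV} used linear programming duality to show that linear estimators are nearly optimal under a continuity assumption. Polyanskiy and Wu \cite{PW} related separable functionals of independent observations to a $\chi^2$-modulus of continuity, which is an optimization over priors. Local polynomial approximation gives general upper bounds in \cite{HJW,HO}. Collier and Comminges \cite{CC} studied general additive functionals of a Gaussian mean.

In the quantum model, entropy and spectrum estimation were long known only with order $k^2$ copies \cite{OW,AISW}. Recent papers broke this barrier and proved nearly quadratic lower bounds \cite{PSTW,FOW}. Optimal or nearly optimal estimators are now available for the von Neumann entropy \cite{CGW}, for R\'enyi and Tsallis entropies \cite{CW}, and for the spectrum \cite{BST}. The closest work to ours is that of Wang \cite{Wang}, whose master theorem derives lower bounds for functionals $\Tr\Phi(k\rho)/k$ from polynomial approximation of $\Phi$. The upper bounds that match it have been proved problem by problem. Table~\ref{tab:old} gives an overview.

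\begin{table}[tb]
\centering
\caption{Scope of earlier results.}\label{tab:old}
\begin{tabular}{llll}
\toprule
model & $\phi$ & result & \\
\midrule
classical & $p^\alpha$, $-p\ln p$ & minimax rates & \cite{JVHW,WY}\\
classical & prescribed divergence speed & minimax rates & \cite{FS}\\
quantum & $p^\alpha$, $-p\ln p$ & tight or nearly tight sample complexity & \cite{CGW,CW,Wang}\\
quantum & $\Phi(kp)/k$ & lower bounds & \cite{Wang}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Contributions}

We show that the following quantity governs both models for all $\phi$. For an interval $I$, let
\[
E_L(\phi,I)=\inf_{\deg Q\le L}\sup_{y\in I}|\phi(y)-Q(y)|,\qquad
\bar E_L(\phi,I)=\inf_{\deg Q\le L}\sup_{y\in I}\frac{|\phi(y)-Q(y)|}{w(y)} .
\]

\begin{definition}[Approximation modulus]\label{def:psi}
For real $t\ge1$ and $x\in[0,1]$, put
\[
\begin{array}{lll}
\text{classical model:}& m(x)=\min\{k,1/x,t\},&\beta(x)=1,\\[2pt]
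\text{quantum model:}& m(x)=\min\{k,1/x,\sqrt t\},&\beta(x)=m(x).
\end{array}
\]
In both models let $g(x)=\sqrt{m(x)\beta(x)}$, $\ell(x)=\lceil\log_2g(x)\rceil$, and
\[
\sigma_L(x)=\sqrt{\frac{\beta(x)+L}{t}},\qquad I_L(x)=\{y\in[0,1]:h(x,y)\le\sigma_L(x)\}.
\]
The \emph{approximation modulus} of $\phi$ is
\[
\boxed{\ \Psi(t)=\sup_{x\in[0,1]}\ \max_{0\le L\le\ell(x)}\ \frac{2^L}{g(x)}\,\bar E_L\big(\phi,I_L(x)\big).\ }
\]
\end{definition}

Informally, $m(x)$ counts the eigenvalues that can lie near $x$, and $\beta(x)$ counts how many of them the measurement noise mixes together. Call $t$ \emph{dense} if $t\ge Ck\ln k$ in the classical model, or $t\ge Ck^2$ in the quantum model, where $C$ is a large universal constant. For dense $t$ the weight can be removed (see the Appendix):
\begin{equation}\label{eq:dense}
\Psi(t)\asymp\sup_x\max_{0\le L\le\ell(x)}2^L\sqrt{\frac{m(x)}{\beta(x)}}\;E_L\big(\phi,I_L(x)\big),\qquad m(x)=\min\{k,1/x\}.
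\end{equation}
The term $L=0$ is the familiar variance term, and the term $L=\ell(x)$ is the familiar bias term $mE_\ell$. The degrees in between account for oscillating functions.

Theorem~\ref{thm:main} states that the minimax error is $\Psi(n)$, up to universal factors in the error and in $n$. For the classical model, this answers the question of \cite{FS} at the level of sample complexity. For the quantum model it is, to our knowledge, the first pair of matching bounds that holds for arbitrary $\phi$. Table~\ref{tab:new} lists two evaluations.

\begin{table}[tb]
\centering
\caption{The order of $R^*(n,k;\phi)$ for dense $n$ (Corollaries~\ref{cor:holder} and~\ref{cor:div}).}\label{tab:new}
\begin{tabular}{lll}
\toprule
$\phi$ & classical & quantum\\
\midrule
worst $\alpha$-H\"older function, $0<\alpha\le1$ & $\dfrac{k^{2-\alpha}}{(n\ln k)^\alpha}$ & $\dfrac{k^2}{(n\ln^2k)^\alpha}$\\[10pt]
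second divergence speed $p^\alpha$, $0<\alpha<1$ & $\dfrac{k^2}{(n\ln k)^{2\alpha}}+\dfrac{k^{2-2\alpha}}n$ & $\dfrac{k^{2+2\alpha}}{(n\ln^2k)^{2\alpha}}+\dfrac{k^{2-2\alpha}}n$\\
\bottomrule
\end{tabular}
\end{table}

The upper bound joins the local approximants into one polynomial whose derivative is controlled on complex discs. Joining by polynomial step functions is a standard device in approximation theory. We bound the variance through the quantum Hoeffding decomposition \cite{GB}; related derivative formulas are used in \cite{CGW}. The lower bound hides one eigenvalue along a Haar-random direction, as in \cite{Wang}. Two fuzzy hypotheses would require $\theta$ to concentrate under the priors, which can fail for general $\phi$. We avoid that requirement by following the phase of the estimator's characteristic function along a path of priors.

\section{Preliminaries}

We often drop the argument $x$. Definition~\ref{def:psi} gives
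\begin{equation}\label{eq:basic}
m\beta\le t,\qquad \ell\le m,\qquad g\le2^\ell<2g,\qquad \sigma_L^2\le\min\Big\{\frac{1+L}m,\frac{2m}t\Big\}\quad(L\le\ell).
\end{equation}
Moreover, either $m\in\{k,1/x\}$ or $m\beta=t$.

\subsection{Weak Schur Sampling}

The symmetric group $S_n$ permutes the factors of $(\mathbb C^k)^{\otimes n}$. Measuring the isotypic component yields a Young diagram $\Lambda=(\Lambda_1\ge\Lambda_2\ge\cdots)$. We use two standard facts \cite{OW,OW2}.
\begin{itemize}
\item For $1\le d\le n$, the average $\mathcal C_d$ of all $d$-cycles is Hermitian. It acts on the component $\Lambda$ as a scalar $\mathcal C_d(\Lambda)$, and $\Tr(\mathcal C_d\rho^{\otimes n})=\Tr\rho^d$.
\item The row length $\Lambda_1$ has the law of the length of a longest weakly increasing subsequence in a word of $n$ i.i.d.\ letters with probabilities $p_i$. The letters may be ordered in any way.
\end{itemize}
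In the classical model, $\Lambda$ denotes the sorted histogram and $\mathcal C_d(\Lambda)=\sum_i(\Lambda_i)_d/(n)_d$. Again $\E\,\mathcal C_d(\Lambda)=\Tr\rho^d$.

\subsection{Polynomial Approximation}

\begin{lemma}\label{lem:growth}
If $\deg Q\le D$ and $|Q|\le1$ on $[u-r,u+r]$, then $|Q(\zeta)|\le\exp(D|\zeta-u|/r)$ for all $\zeta\in\mathbb C$.
\end{lemma}
\begin{proof}
Write $(\zeta-u)/r=\cos(a+\mathrm ib)$. Bernstein's growth inequality \cite{DL} gives $|Q(\zeta)|\le e^{D|b|}$, and $|b|\le\sinh|b|\le|\cos(a+\mathrm ib)|$.
\end{proof}

\begin{lemma}\label{lem:dual}
The infimum defining $\bar E_L(\phi,I)$ is attained. It equals the supremum of $\int\phi\,d\nu$ over finitely supported signed measures $\nu$ on $I$ that annihilate the polynomials of degree at most $L$ and satisfy $\int w\,d|\nu|\le1$.
\end{lemma}
\begin{proof}
On a finite set this is linear programming duality. The polynomials that lie within a given distance of $\phi$ at $L+1$ fixed points form a compact set. Hence a weighted error bound that is achievable on every finite subset of $I$ is achievable on $I$.
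\end{proof}

\section{Main Results}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that, in both models, for every $k\ge3$, every bounded Borel $\phi$ with $\phi(0)=\phi(1)=0$, and every $n\ge C$,
\[
C^{-1}\,\Psi(Cn)\ \le\ \eps^*(n,k;\phi)\ \le\ \sqrt{3R^*(n,k;\phi)}\ \le\ C\,\Psi(n/C).
\]
\end{theorem}

This combines Theorems~\ref{thm:upper} and~\ref{thm:lower} below. To restate it as a sample complexity, let $t^*(\eps)=\inf\{t\ge1:\Psi(t)\le\eps\}$. The number of copies needed for accuracy $\eps$ then lies between $C^{-1}t^*(C\eps)$ and $Ct^*(\eps/C)$ for a universal $C$. If $\Psi$ changes by a bounded factor when $t$ does, then $R^*$ has the order of $\Psi(n)^2$.

The following corollaries are proved in the Appendix. The first concerns non-differentiable functions.

\begin{corollary}\label{cor:holder}
Let $0<\alpha\le1$ and let $n$ be dense. If $|\phi(x)-\phi(y)|\le|x-y|^\alpha$, then $R^*$ is at most the rate in the first row of Table~\ref{tab:new}. That rate is attained by $|x-1/k|^\alpha$. The constants depend only on $\alpha$.
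\end{corollary}

Following \cite{FS}, a function $\phi\in C[0,1]\cap C^2(0,1)$ has \emph{second divergence speed} $p^\alpha$ if $|\phi''(p)|-cp^{\alpha-2}$ is bounded on $(0,1)$ for some $c>0$.

\begin{corollary}\label{cor:div}
Let $\phi$ have second divergence speed $p^\alpha$ with $0<\alpha<1$. For dense $n$, the risk $R^*$ has the order in the second row of Table~\ref{tab:new}. For smaller $n$ it is bounded away from zero. The constants depend only on $\phi$.
\end{corollary}

For $\alpha\le1/2$, the classical rate is stated in \cite{FS} as $k^2/(n\ln n)^{2\alpha}$ when $k\gtrsim\ln^4n$, and smaller alphabets are left open. Corollary~\ref{cor:div} covers all $k\ge3$ and shows that the logarithm is $\ln k$. The rate stated in \cite{FS} is therefore too small when $\ln k=o(\ln n)$.

\section{Estimator}\label{sec:est}

Fix $t\ge1$ and put $W=\Psi(t)$. We split
\[
\phi=\phi_1+\psi,\qquad \phi_1(x)=\phi(\min\{x,0.9\}),
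\]
and regard $\phi_1$ as a function on $[0,\infty)$. Since $\psi$ vanishes on $[0,0.9]$, we have $\Tr\psi(\rho)=\psi(\max_ip_i)$. The part $\phi_1$ is replaced by the following polynomial, which is constructed in Section~\ref{sec:poly}.

\begin{proposition}\label{prop:poly}
There are a universal $\eta\in(0,1)$ and a real polynomial $f(x)=\sum_dc_dx^d$ with $\deg f\lesssim t$ such that the following hold for all $x\in[0,1]$.
\begin{enumerate}
\item[(i)] $|\phi_1(x)-f(x)|\lesssim W\,w(x)$.
\item[(ii)] For $1\le j\le\deg f$, put $\delta_j(x)=\eta\sigma_j(x)$ and $s_j(x)=\delta_j(x)(\sqrt x+\delta_j(x))$. Then
\[
|f'(z)|\lesssim\frac{e^jW}{s_j(x)}\sqrt{\frac{\beta(x)}{m(x)}}\qquad\text{for all complex $z$ with }|z-x|\le s_j(x).
\]
\end{enumerate}
\end{proposition}

For $n\ge\deg f$, the estimator measures $\Lambda$ and returns
\begin{equation}\label{eq:est}
\hat\theta=T(\Lambda)+\psi(\Lambda_1/n),\qquad T=c_0k+\sum_{d\ge1}c_d\,\mathcal C_d .
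\end{equation}
The first summand is unbiased for $\Tr f(\rho)$.

\section{Upper Bound Analysis}

\begin{theorem}\label{thm:upper}
There is a universal $C$ such that, for $t\ge1$ and $n\ge Ct$, the estimator \eqref{eq:est} satisfies $\sup_\rho\E(\hat\theta-\theta(\rho))^2\lesssim\Psi(t)^2$.
\end{theorem}

Proposition~\ref{prop:poly}(i) and $\sum_iw(p_i)=2$ give $|\Tr f(\rho)-\Tr\phi_1(\rho)|\lesssim W$. The theorem therefore follows from Lemmas~\ref{lem:var} and~\ref{lem:top} below.

\subsection{Variance of the Polynomial Estimator}

For $\mathbf i\in\{1,\dots,k\}^j$, let $\Stab(\mathbf i)$ be its stabilizer in $S_j$.

\begin{lemma}\label{lem:hoeff}
We have $\Var T\le\sum_{j=1}^{\deg f}(e/n)^jV_j$, where
\[
V_j=\frac1{j!}\sum_ip_i^jf^{(j)}(p_i)^2\ \text{ (classical)},\qquad
V_j=\frac1j\sum_{\mathbf i}|\Stab(\mathbf i)|\,p_{i_1}\cdots p_{i_j}\,f'[p_{i_1},\dots,p_{i_j}]^2\ \text{ (quantum)}.
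\]
\end{lemma}
\begin{proof}
By continuity we may assume that $\rho$ has full rank. We work in its eigenbasis, and in the classical model we use only diagonal operators. Give the operators on one copy the inner product $\langle X,Y\rangle=\Tr(\rho X^*Y)$, and give the operators on several copies the tensor product inner product. The map $\Pi X=X-\Tr(\rho X)I$ is the orthogonal projection onto $I^\perp$. Let $T_j$ be the partial trace of $T(I^{\otimes j}\otimes\rho^{\otimes(n-j)})$ over the last $n-j$ copies. Decompose each factor by $\Pi$ and its complement. Since $T$ is permutation invariant,
\[
\Var T=\sum_{j\ge1}\binom nj\|\Pi^{\otimes j}T_j\|^2 .
\]

Let $K_j$ be the permutation invariant operator with $\Tr(K_jH^{\otimes j})=\frac{d^j}{ds^j}\Tr f(\rho+sH)|_{s=0}$ for all $H$. If $\Tr H=0$, then unbiasedness gives $\Tr f(\rho+sH)=\Tr(T(\rho+sH)^{\otimes n})$. By polarization, $K_j-(n)_jT_j$ has zero trace against every tensor product of traceless operators. The operator $\rho X^*$ is traceless for $X\perp I$, so $\Pi^{\otimes j}K_j=(n)_j\Pi^{\otimes j}T_j$. Therefore
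\[
\Var T\le\sum_{j\ge1}\frac{\|K_j\|^2}{j!\,(n)_j},\qquad\text{where }(n)_j\ge(n/e)^j .
\]

In the classical model, $K_j$ has the entry $f^{(j)}(p_i)$ at $(i,\dots,i)$ and is zero elsewhere. In the quantum model, expanding monomials shows that the derivative equals
\[
(j-1)!\sum_{\mathbf i}f'[p_{i_1},\dots,p_{i_j}]\,H_{i_1i_2}\cdots H_{i_ji_1}.
\]
Thus $K_j$ is the diagonal operator with entries $f'[p_{i_1},\dots,p_{i_j}]$, multiplied by the sum of all $j$-cycles. At most $(j-1)!\,|\Stab(\mathbf i)|$ pairs of $j$-cycles $\pi,\pi'$ satisfy $\pi^{-1}\pi'\in\Stab(\mathbf i)$. Hence $\|K_j\|^2\le j!\,V_j$ in both models.
\end{proof}

\begin{lemma}\label{lem:var}
If $n\ge Ct$ with a large universal $C$, then $\Var T\lesssim W^2$.
\end{lemma}
\begin{proof}
Fix $j$ and $x_1,\dots,x_j\in[0,1]$. Let $\Omega$ be the union of the discs $|z-x_l|<s_j(x_l)$. Then
\[
f'[x_1,\dots,x_j]=\frac1{2\pi\mathrm i}\oint_{\partial\Omega}\frac{f'(z)\,dz}{\prod_l(z-x_l)} .
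\]
On $\partial\Omega$ we have $|z-x_l|\ge s_j(x_l)$ for every $l$. The part of $\partial\Omega$ on the $l$th circle has length at most $2\pi s_j(x_l)$. Proposition~\ref{prop:poly}(ii) now gives
\begin{equation}\label{eq:dd}
|f'[x_1,\dots,x_j]|\lesssim je^jW\max_l\sqrt{\frac{\beta(x_l)}{m(x_l)}}\ \prod_l\frac1{s_j(x_l)} .
\end{equation}

Put $q_i=p_i/s_j(p_i)^2$ and $\xi_i=p_i/(p_i+\delta_j(p_i)^2)\le1$. Then
\begin{equation}\label{eq:q}
q_i\le\frac{t\,\xi_i}{\eta^2(\beta(p_i)+j)},\qquad\sum_i\frac{\xi_i}{m(p_i)}\lesssim1 .
\end{equation}
The second bound follows from $\xi_i/m\lesssim w(p_i)$. This is clear if $m\in\{k,1/p_i\}$. Otherwise $m\beta=t$, so $m\delta_j^2\ge\eta^2$ and $\xi_i/m\le p_i/\eta^2$.

In the classical model, $f^{(j)}(p)=(j-1)!f'[p,\dots,p]$. So \eqref{eq:dd} and \eqref{eq:q} give
\[
V_j\lesssim e^{2j}W^2\sum_i\frac{j!\,q_i^j}{m(p_i)}\lesssim W^2(e^2t/\eta^2)^j .
\]
In the quantum model, use $|\Stab(\mathbf i)|=\prod_l(1+\#\{l'<l:i_{l'}=i_l\})$ and sum over $i_j,\dots,i_1$ in this order. The result is
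\[
V_j\lesssim je^{2j}W^2\sum_{\mathbf i}|\Stab(\mathbf i)|\,q_{i_1}\cdots q_{i_j}\le je^{2j}W^2\Big(\sum_iq_i+j\max_iq_i\Big)^j .
\]
Since $\beta=m$, the last bracket is $O(t)$ by \eqref{eq:q}. In both models the series in Lemma~\ref{lem:hoeff} is therefore $O(W^2)$ once $n/t$ is large.
\end{proof}

\subsection{The Largest Eigenvalue}

For $x\ge1/2$ we have $g(x)\le2$. The term $L=0$ of $\Psi$ then shows that $\phi$ varies by $O(W)$ on $\{y:h(x,y)\le t^{-1/2}\}$. Chaining such intervals yields
\begin{equation}\label{eq:chain}
|\phi(x)-\phi(y)|\lesssim W\big(1+\sqrt t\,h(x,y)\big),\qquad x,y\in[\tfrac12,1].
\end{equation}
Applying this to $\max\{x,0.9\}$ and $\max\{y,0.9\}$ gives
\begin{equation}\label{eq:psi}
|\psi(x)-\psi(y)|\lesssim W\big(1+\sqrt t\,|\sqrt{1-x}-\sqrt{1-y}|\big),\qquad x,y\in[0,1].
\end{equation}

\begin{lemma}\label{lem:top}
If $n\ge t$ and $p_1=\max_ip_i$, then $\E(\psi(\Lambda_1/n)-\psi(p_1))^2\lesssim W^2$.
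\end{lemma}
\begin{proof}
Draw a word of $n$ i.i.d.\ letters, ordered so that the letter with probability $p_1$ is the largest. Let $N$ count that letter, and let $J$ be the length of a longest weakly increasing subsequence. In both models we can realize $\Lambda_1$ so that $N\le\Lambda_1\le J$.

Suppose $p_1\le0.6$, and let $d=\lceil0.9n\rceil$. The probability that $d$ given letters are weakly increasing is the coefficient of $z^d$ in $\prod_i(1-zp_i)^{-1}$. At $z=3/2$ this product is $O(1)$. Hence
\[
\Pr(J\ge d)\lesssim\binom nd(2/3)^d\le e^{-0.03n}.
\]
Now $\psi(p_1)=0$, and $\sup|\psi|\lesssim W\sqrt t$ by \eqref{eq:psi}. The claim follows in this case.

Suppose $p_1>0.6$. We use a random walk comparison in the spirit of \cite{OW2}. Let the walk step down at the largest letter and up at every other letter. A weakly increasing subsequence ends with all of its largest letters, so $J-N$ is at most the maximum of the walk. That maximum reaches $a$ with probability at most $(2/3)^a$. Therefore $\E(\Lambda_1-N)\le2$, and
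\[
\E\big(\sqrt{1-\Lambda_1/n}-\sqrt{1-p_1}\big)^2\le\frac{2\,\E(\Lambda_1-N)}n+2\,\E\big(\sqrt{1-N/n}-\sqrt{1-p_1}\big)^2\le\frac6n .
\]
Now apply \eqref{eq:psi}.
\end{proof}

\section{Lower Bound Analysis}

\begin{theorem}\label{thm:lower}
There is a universal $C$ such that $\Psi(t)\lesssim\eps^*(n,k;\phi)$ whenever $n\ge1$ and $t\ge Cn$.
\end{theorem}

Fix $\eps>\eps^*(n,k;\phi)$ and an estimator of accuracy $\eps$. We modify it in two ways. First, we take the median of a constant number of repetitions. This lowers the failure probability to a small universal constant $\delta_0\le1/3$, chosen in Lemma~\ref{lem:phase}. We keep the letter $n$ for the enlarged sample size. Second, we apply one Haar-random unitary to all copies, or one random permutation of the alphabet in the classical model. The law of $\hat\theta$ then depends only on the spectrum of $\rho$.

Assume that $t/n$ exceeds a large universal constant. For each $x$ and each $L\le\ell(x)$ we shall prove
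\begin{equation}\label{eq:goal}
\bar E_L(\phi,I_L(x))\lesssim K:=\eps\,g(x)2^{-L}.
\end{equation}
By \eqref{eq:basic}, $\eps\le2K$.

\subsection{Two-Point Bounds}

\begin{lemma}\label{lem:two}
(a) If $P,Q$ are distributions with $\|\sqrt P-\sqrt Q\|_2\le1/(4\sqrt n)$, then $|\theta(P)-\theta(Q)|\le2\eps$.
(b) $\|\phi\|_\infty\lesssim\eps\sqrt n$.
(c) $|\phi(x)-\phi(y)|\lesssim\eps(1+\sqrt n\,h(x,y))$ for all $x,y\in[0,1]$.
\end{lemma}
\begin{proof}
On diagonal states, every estimator is a randomized function of classical samples. In (a), the two sample laws are at total variation distance at most $1/4$. So the two success events cannot be disjoint, which proves (a). Chaining along a great circle gives, for all $P$ and $Q$,
\begin{equation}\label{eq:two}
|\theta(P)-\theta(Q)|\lesssim\eps\big(1+\sqrt n\,\|\sqrt P-\sqrt Q\|_2\big).
\end{equation}

Since $\theta$ vanishes at a point mass, $D:=\sup_P|\theta(P)|\lesssim\eps\sqrt n$. For $x\le1/2$, comparing $(x,x,1-2x)$ with $(2x,1-2x)$ gives $|\phi(x)|\le\frac12\|\phi\|_\infty+D$. For $x>1/2$ we have $|\phi(x)|\le D+|\phi(1-x)|$. Hence $\|\phi\|_\infty\le4D$, which is (b).

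For $x,y\le1/2$, apply \eqref{eq:two} to $(x,(1-x)V,(1-x)(1-V))$ and to the same vector with $y$ in place of $x$. Average over $V$ uniform on $[0,1]$. The last two coordinates contribute $\frac2{1-x}\int_0^{1-x}\phi$, which is $O(\|\phi\|_\infty)$-Lipschitz in $x$. This proves (c) on $[0,1/2]$. Applying \eqref{eq:two} to $(x,1-x)$ and $(y,1-y)$ transfers it to $[1/2,1]$. The remaining case follows by passing through $1/2$.
\end{proof}

Let $m_*$ be a large universal constant, and suppose $m(x)\le m_*$. Since $t$ is large, either $k\le m_*$ or $x\ge1/m_*$. In both cases $w\gtrsim1$ on $I_L(x)$, and $\sigma_L^2\lesssim1/t$. So Lemma~\ref{lem:two}(c) implies \eqref{eq:goal}. From now on we assume $m=m(x)>m_*$.

\subsection{Hiding One Eigenvalue}

Write $\sigma=\sigma_L(x)$ and $I_L(x)=[y_-,y_+]$, and put
\[
x_0=x+\sigma^2,\qquad s=\sigma\sqrt{x_0},\qquad\mathcal J=\{y\ge0:|y-x_0|\le3s\}.
\]
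Then $I_L(x)\subset\mathcal J\subset[0,4x_0]$. By \eqref{eq:basic}, $x_0\le(L+2)/m$ in the classical model and $x_0\le3/m$ in the quantum model. Set
\[
M=\Big\lfloor\frac m{8(L+2)}\Big\rfloor\ \text{ (classical)},\qquad M=\Big\lfloor\frac m{24}\Big\rfloor\ \text{ (quantum)}.
\]
Then $Mx_0\le1/8$. For large $m_*$ we also have $M\ge1$ and $w(4x_0)\le1/8$.

For a finite multiset $Y\subset\mathcal J$, let $|Y|=\sum_{y\in Y}w(y)$, and let $Y+y$ be $Y$ with $y$ added. For $|Y|\le3/8$ and $U\in[1/8,1/4]$, let $\rho(Y,U)$ be the diagonal state with entries
\[
Y,\qquad M-1\text{ copies of }x_0,\qquad U,\qquad z_Y-U,\qquad\text{where }z_Y=1-(M-1)x_0-\sum_{y\in Y}y,
\]
padded with zeros. There are at most $3k/8+k/16+2\le k$ listed entries. Also $z_Y\ge1/2$, so the last listed entry is at least $1/4$.

Put $\omega=\delta_0/\eps$. Every state satisfies
\begin{equation}\label{eq:cf}
\E_\rho\big|e^{\mathrm i\omega(\hat\theta-\theta(\rho))}-1\big|^2\le\delta_0^2+4\delta_0\le5\delta_0 .
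\end{equation}
For small $\delta_0$ we may therefore define, with the principal argument,
\[
b(\rho)=\omega^{-1}\arg\E_\rho\,e^{\mathrm i\omega(\hat\theta-\theta(\rho))},\qquad|b(\rho)|\le\frac\pi{6\omega}\lesssim\eps .
\]
This quantity plays the role of the bias.

\begin{lemma}\label{lem:phase}
Fix $U$ and $Y$ with $|Y|\le1/4$, and write $\rho_y=\rho(Y+y,U)$. There is an analytic function $\mathcal L$ on the disc $|z-x_0|\le24s$ such that
\[
|\mathcal L(z)-\mathcal L(x_0)|\lesssim\eps\,2^{L/2}\sqrt{\beta/m}
\]
on the disc, and
\begin{equation}\label{eq:phase}
b(\rho_y)=\operatorname{Im}\mathcal L(y)-\theta(\rho_y)+\theta(\rho_{x_0}),\qquad y\in\mathcal J.
\end{equation}
\end{lemma}
\begin{proof}
The state $\rho_*=\rho_{x_0}$ equals $x_0I$ on a coordinate subspace of dimension $M$. In the quantum model, let $v$ be a uniformly random unit vector of that subspace. In the classical model, let $v$ be a uniformly random one of its $M$ basis vectors. Let $e$ be the basis vector of the last listed entry $p_e\ge1/4$, and put $H_v=vv^*-ee^*$. Then $\rho_*+(y-x_0)H_v$ has the spectrum of $\rho_y$.

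For complex $z$ define
\[
Z(z)=\E_v\big(\rho_*+(z-x_0)H_v\big)^{\otimes n}-\rho_*^{\otimes n},\qquad\chi(z)^2=\Tr\big(Z^*(\rho_*^{-1})^{\otimes n}Z\big),
\]
with the inverse taken on the support. Let $v'$ be an independent copy of $v$. Since $\Tr H_v=0$,
\[
\chi^2=\E\Big(1+|z-x_0|^2\Big(\frac{|\langle v,v'\rangle|^2}{x_0}+\frac1{p_e}\Big)\Big)^n-1\le e^{a/(2M)}\,\E\,e^{a|\langle v,v'\rangle|^2}-1,
\]
where $a=n|z-x_0|^2/x_0$. On the disc, $a\le576(\beta+L)n/t$.

In the quantum model, $a\le M/2$ because $t/n$ is large, and $\E|\langle v,v'\rangle|^{2i}\le i!/M^i$. Hence $\chi^2\lesssim1$. In the classical model, $a\le(1+L)/10$ and $\E\,e^{a|\langle v,v'\rangle|^2}\le1+e^a/M$. Hence $\chi^2\lesssim e^{2a}/M\lesssim2^L/m$, and here $2^L<2\sqrt m$. In both models,
\begin{equation}\label{eq:chi}
\chi^2\lesssim\min\{1,\ 2^L\beta/m\},
\end{equation}
with a constant that does not depend on $\delta_0$.

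Let $\mathsf M$ be the POVM of the estimator, and put
\[
X=\int e^{\mathrm i\omega(\tau-\theta(\rho_*))}\,\mathsf M(d\tau),\qquad A(z)=\Tr\big(X(\rho_*^{\otimes n}+Z(z))\big).
\]
The Kadison--Schwarz inequality and \eqref{eq:cf} give $\Tr(\rho_*^{\otimes n}(X-I)^*(X-I))\le5\delta_0$. Since $\Tr Z=0$, the Cauchy--Schwarz inequality gives
\[
|A(z)-A(x_0)|=|\Tr((X-I)Z)|\le\sqrt{5\delta_0}\,\chi(z).
\]
Also $|A(x_0)-1|\le\sqrt{5\delta_0}$. By \eqref{eq:chi} we can fix $\delta_0$ so that $|A-1|\le1/2$ on the disc. Then $\mathcal L=\omega^{-1}\log A$ is analytic and obeys the stated bound.

For $y\in\mathcal J$, the symmetry of the estimator gives $A(y)=\E_{\rho_y}e^{\mathrm i\omega(\hat\theta-\theta(\rho_*))}$. So the two sides of \eqref{eq:phase} differ by an integer multiple of $2\pi/\omega$, and they agree at $y=x_0$. Both $|b|$ and $|\operatorname{Im}\mathcal L|$ are at most $\pi/(6\omega)$. By Lemma~\ref{lem:two}(a), $\theta(\rho_y)$ changes by at most $2\eps=2\delta_0/\omega$ between sufficiently close values of $y$. The integer is therefore locally constant on the interval $\mathcal J$, and so it is zero.
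\end{proof}

\subsection{Averaging Along a Path of Priors}

Let $\nu$ be a signed measure on $I_L(x)$ as in Lemma~\ref{lem:dual}. Give $U$ a fixed smooth density supported in $[1/8,1/4]$, and put $\bar b(Y)=\E_U\,b(\rho(Y,U))$.

\begin{lemma}\label{lem:step}
If $|Y|\le1/4$, then $\int\bar b(Y+y)\,d\nu(y)=-\int\phi\,d\nu+O(K)$.
\end{lemma}
\begin{proof}
Put $\vartheta=(y_+-y_-)/w(y_+)$. The ratio $(y-y_-)/w(y)$ increases with $y$, and $\nu$ annihilates constants. So every smooth function $q$ satisfies
\begin{equation}\label{eq:nu}
\Big|\int q\,d\nu\Big|\le\vartheta\sup_{I_L(x)}|q'| .
\end{equation}
We claim that $\vartheta\le6ms$. If $m\in\{k,1/x\}$, this holds because $w(y_+)\ge1/m$. Otherwise $ms\ge m\sigma^2\ge1\ge\vartheta$.

Let $G(z)=\E\,\phi(z-U)$ for $z\in[1/2,1]$. Differentiating the density of $U$ and using Lemma~\ref{lem:two}(b), we get $|G'|,|G''|\lesssim\eps\sqrt n$. By \eqref{eq:phase},
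\[
\bar b(Y+y)=\E_U\operatorname{Im}\mathcal L(y)-\phi(y)-G(z_Y-y)+\text{a term independent of }y .
\]

Subtract from $\mathcal L$ its Taylor polynomial of degree $L$ at $x_0$, which $\nu$ annihilates. By Cauchy's estimates, the derivative of the remainder on $\mathcal J$ is $O(\eps2^{L/2}\sqrt{\beta/m}\,(L+1)8^{-L}/s)$. Then \eqref{eq:nu} gives $\int\operatorname{Im}\mathcal L\,d\nu=O(\eps g2^{-L})$.

It remains to bound $\int G(z_Y-y)\,d\nu(y)$. If $L=0$, then $x_0\le3/m$, and \eqref{eq:nu} gives the bound $O(ms\,\eps\sqrt n)=O(\eps g)$. If $L\ge1$, we first subtract the tangent line at $y_-$. This gives the bound $O(\vartheta(y_+-y_-)\eps\sqrt n)$. It is $O(\eps)$, because
\[
\vartheta(y_+-y_-)\le4(\sqrt{y_+}-\sqrt{y_-})^2\le16\sigma^2\lesssim t^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\varsigma$ equal $1$ on $[0,1/8]$ and $0$ on $[1/4,\infty)$, and let it be linear in between. Put $F(Y)=\varsigma(|Y|)\bar b(Y)$, understood as zero for $|Y|\ge1/4$. Then $|F|\lesssim\eps$. We have $|\varsigma(|Y+y|)-\varsigma(|Y|)|\le8w(y)$ and $\int w\,d|\nu|\le1$. Together with Lemma~\ref{lem:step}, this gives for every $Y$
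\begin{equation}\label{eq:F}
\int F(Y+y)\,d\nu(y)=-\varsigma(|Y|)\int\phi\,d\nu+O(K).
\end{equation}

Write $\nu=\nu_+-\nu_-$. For $\tau\in[0,1]$, let $Y_\tau$ be a Poisson point process with the finitely supported intensity $((1-\tau)\nu_-+\tau\nu_+)/16$. Then $\E|Y_\tau|\le1/16$, so $\E\,\varsigma(|Y_\tau|)\ge1/2$. Differentiating the Poisson probabilities and using $\int d\nu=0$, we get
\[
\frac d{d\tau}\E F(Y_\tau)=\frac1{16}\,\E\int\big(F(Y_\tau+y)-F(Y_\tau)\big)\,d\nu(y)=\frac1{16}\,\E\int F(Y_\tau+y)\,d\nu(y).
\]
Integrate over $\tau$. The left side gives $O(\eps)$, so \eqref{eq:F} yields $|\int\phi\,d\nu|\lesssim K$. Lemma~\ref{lem:dual} now proves \eqref{eq:goal}.
\end{proof}

\section{Analysis of the Polynomial Approximation}\label{sec:poly}

This section proves Proposition~\ref{prop:poly}. We use the variable $u=\sqrt x$, and we regard $m,\beta,g,\ell,\sigma_L$ as functions of $u\in[0,1]$.

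\subsection{Local Approximants and Their Scales}

Let $\kappa=1/100$. For each $u$ and each $L\le\ell(u)$ there is a polynomial $P_{u,L}$ of degree at most $L$ with
\begin{equation}\label{eq:local}
|\phi_1(v^2)-P_{u,L}(v^2)|\lesssim W\,g(u)2^{-L}\,w(v^2)\qquad\text{for real }v\text{ with }|v-u|\le\kappa\sigma_L(u).
\end{equation}
Indeed, if $u+\kappa\sigma_L\le\sqrt{0.9}$, then $h(u^2,v^2)\le4|v-u|$. So $v^2\in I_L(u^2)$, and the best approximant in Definition~\ref{def:psi} works. Otherwise $\kappa\sigma_L\le0.015$ forces $v^2\ge1/2$, $m\le2$ and $\sigma_L\le2/\sqrt t$. The constant $\phi(0.9)$ then works, by \eqref{eq:chain}. We also note from \eqref{eq:basic} that $w(v^2)\lesssim(1+L)/m(u)$ on the interval in \eqref{eq:local}.

Define
\[
\lambda(u)=1+\ln m(u),\qquad\gamma(u)=\max\{\beta(u),\lambda(u)\},\qquad r(u)=\frac\kappa2\sqrt{\frac{\gamma(u)}t}.
\]
Thus $\gamma=\lambda$ in the classical model and $\gamma=m$ in the quantum model. These functions are nonincreasing, and $\ell\le2\lambda$ and $r\le\kappa\sigma_\ell$.

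\begin{lemma}\label{lem:slow}
For $u,v\in[0,1]$, both $\lambda(u)/\lambda(v)$ and $\gamma(u)/\gamma(v)$ are at most $2(1+|u-v|/r(0))^2$.
\end{lemma}
\begin{proof}
The function $u^2m(u)$ is nondecreasing, and $(1+\ln m)/m$ decreases in $m\ge1$. So $u^2\lambda(u)$ and $u^2\gamma(u)$ are nondecreasing. In the quantum model $m(r(0))=m(0)$. In the classical model $m(r(0))\ge m(0)/\lambda(0)$, and hence $\lambda(r(0))\ge\lambda(0)-\ln\lambda(0)\ge\lambda(0)/2$.

We may assume $u<v$. Put $u'=\max\{u,r(0)\}$, so that $\lambda(u')\ge\lambda(u)/2$. If $v\le u'$, we are done. Otherwise $\lambda(v)\ge(u'/v)^2\lambda(u')$ and $v/u'\le1+(v-u)/r(0)$. The same argument applies to $\gamma$.
\end{proof}

Let $u_0=0$ and $u_{i+1}=u_i+r(u_i)/4$, and keep the finitely many points with $u_i\le1$. A subscript $i$ means evaluation at $u_i$; in particular $w_i=w(u_i^2)\le2/m_i$. Put $P_i=P_{u_i,\ell_i}$, and for $i\ge1$ put $D_i=P_i-P_{i-1}$. Since $u_i\ge r_0/4$ for $i\ge1$, Lemma~\ref{lem:slow} and \eqref{eq:local} give
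\begin{equation}\label{eq:D}
\deg D_i\lesssim\lambda_i,\qquad|D_i(v^2)|\lesssim Ww_i\quad\text{for }|v-u_i|\le r_i/2 .
\end{equation}

For $u\in[0,1]$, let $i(u)$ be the largest index with $u_i\le u$, and put $a_i=|u-u_i|/r_i$. Between $u$ and $u_i$ we have $r\gtrsim r_i/(1+a_i)$, by Lemma~\ref{lem:slow}. Hence $|i-i(u)|\lesssim(1+a_i)^2$, and therefore
\begin{equation}\label{eq:sum}
\sum_i(1+a_i)^2e^{-a_i^2/2}\lesssim1 .
\end{equation}

\subsection{Joining the Approximants}

Consider the odd polynomial
\[
\Sigma_N(z)=\frac{\int_0^z(1-y^2/100)^N\,dy}{\int_0^{10}(1-y^2/100)^N\,dy}.
\]
With the convention $\sgn0=1$, it satisfies
\begin{equation}\label{eq:sign}
|\Sigma_N(z)-\sgn v|\lesssim\exp\big(-Nv^2/400+N|z-v|^2\big),\qquad v\in[-2,2],\quad|z-v|\le1 .
\end{equation}
To see this, note that the denominator is $\gtrsim N^{-1/2}$. For $z=v$, the bound follows from $1-y^2/100\le e^{-y^2/100}$. For complex $y$ with $|y|\le3$, we have $|1-y^2/100|\le\exp(-(\operatorname{Re}y)^2/200+(\operatorname{Im}y)^2/50)$. So the integrand is at most $\exp(-Nv^2/400+N|z-v|^2/40)$ on the segment from $v$ to $z$. Integrating along this segment proves \eqref{eq:sign}.

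Let $A$ be a large constant, fixed below, and let $N_i=\lceil A\lambda_i/r_i^2\rceil\lesssim At$. Define polynomials $S_i$ and $\tilde f$ by
\[
S_i(\zeta^2)=1-\tfrac12\big(\Sigma_{N_i}(\zeta+u_i)-\Sigma_{N_i}(\zeta-u_i)\big),\qquad\tilde f=P_0+\sum_{i\ge1}S_iD_i .
\]
The expression for $S_i$ is even in $\zeta$, and $\deg\tilde f\lesssim At$. For each $u\in[0,1]$,
\[
\tilde f-P_{i(u)}=\sum_{i\ge1}e_i,\qquad e_i=(S_i-\mathbf 1\{u\ge u_i\})D_i .
\]
Let $|\zeta-u|\le1$ and $b_i=|\zeta-u|/r_i$. By \eqref{eq:D}, \eqref{eq:sign} and Lemma~\ref{lem:growth},
\begin{equation}\label{eq:e}
|e_i(\zeta^2)|\lesssim Ww_i\exp\Big(\lambda_i\big(-Aa_i^2/400+2Ab_i^2+C_1(a_i+b_i)\big)\Big).
\end{equation}
Here $C_1$ is universal and independent of $A$. The term with $C_1$ can be omitted if $\zeta=u$ and $a_i\le1/2$. We now fix a universal $A\ge400$ such that
\begin{equation}\label{eq:A}
-Aa^2/400+C_1a\le\begin{cases}1/10-a^2&\text{for all }a\ge0,\\-2a^2&\text{for }a\ge1/4.\end{cases}
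\end{equation}
Finally, put $\mathcal E=\tilde f-P_0$ and $f=\tilde f-\mathcal E(0)$. Then $\deg f\lesssim t$.

\begin{proof}[Proof of Proposition~\ref{prop:poly}(i)]
For $\zeta=u$, \eqref{eq:e} and \eqref{eq:A} give $|e_i(u^2)|\lesssim Ww_ie^{-a_i^2}$. Also $w_i\le2w(u^2)+2a_i^2r_0^2$. By \eqref{eq:sum},
\[
|\tilde f(u^2)-P_{i(u)}(u^2)|\lesssim W(w(u^2)+r_0^2),
\]
and in particular $|\mathcal E(0)|\lesssim W(1/k+r_0^2)$. Together with \eqref{eq:local}, this proves (i) for $u\ge c_1r_0$, where $c_1>0$ is any fixed constant.

For smaller arguments, use \eqref{eq:e} with center $u=0$ and $|\zeta|\le c_1r_0$. Then $a_i\ge1/4$ and $b_i\le4c_1a_i$ for all $i\ge1$. If $c_1<1/4$ is small enough, the exponent in \eqref{eq:e} is at most $-a_i^2$. Hence $|\mathcal E(z)|\lesssim W(1/k+r_0^2)$ on the disc $|z|\le c_1^2r_0^2$. For $0\le x\le c_1^2r_0^2$, the Schwarz lemma gives
\[
|f(x)-P_0(x)|=|\mathcal E(x)-\mathcal E(0)|\lesssim W\Big(\frac1k+r_0^2\Big)\frac x{c_1^2r_0^2}\lesssim Ww(x).
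\]
Applying \eqref{eq:local} to $P_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}(ii)]
Fix $u=\sqrt x$ and $j\le\deg f$, and write $\delta=\eta\sigma_j(u)$. Quantities without a subscript are evaluated at $u$. Since $j\lesssim t$, we have $3\delta\le1$ for small $\eta$. We claim that, for a sufficiently small universal $\eta$,
\begin{equation}\label{eq:osc}
|\tilde f(\zeta^2)-P_{u,0}|\lesssim e^jW\sqrt{\beta/m}\qquad\text{for }|\zeta-u|\le3\delta .
\end{equation}
Recall that $P_{u,0}$ is a constant. We bound the three parts of
\[
\tilde f-P_{u,0}=\sum_{i\ge1}e_i+(P_{i(u)}-P_{u,\ell})+\sum_{L=1}^\ell(P_{u,L}-P_{u,L-1}).
\]

{\bfseries First part.}
Lemma~\ref{lem:slow} gives $\beta\le\gamma\lesssim(1+a_i)^2\gamma_i$. Since $\lambda_i\le\gamma_i$, it follows that
\[
\lambda_ib_i^2\lesssim\eta^2\big(\lambda_i(1+a_i^2)+j\big).
\]
Also $2Ab_i^2+C_1b_i\le1/20+O(b_i^2)$. For small $\eta$, \eqref{eq:e} and \eqref{eq:A} therefore give
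\[
|e_i(\zeta^2)|\lesssim Ww_i\,e^{\lambda_i/5-a_i^2/2+j}\lesssim Wm_i^{-4/5}e^{j-a_i^2/2}.
\]
We next check that $m_i^{-4/5}\lesssim(1+a_i)\sqrt{\beta/m}$. This is trivial in the quantum model. In the classical model, $m^{-1/2}$ is a $1$-Lipschitz function of $u$, and $r_i\le\sqrt{\lambda_i/m}$. So $m_i^{-1/2}\le(1+a_i)\sqrt{\lambda_i/m}$, and it remains to note that $m_i^{-3/10}\sqrt{\lambda_i}\lesssim1$. Summing with \eqref{eq:sum} bounds the first part.

{\bfseries Second part.}
The polynomial $P_{i(u)}-P_{u,\ell}$ has degree $O(\lambda)$. By \eqref{eq:local}, its value at $v^2$ is $O(W\lambda/m)$ for $|v-u|\le r/2$. Moreover $\delta/r\lesssim\eta(1+j/\lambda)$. For small $\eta$, Lemma~\ref{lem:growth} bounds its value at $\zeta^2$ by
\[
O\big(W\lambda m^{-1}e^{\lambda/5+j}\big)=O\big(e^jWm^{-1/2}\big).
\]

{\bfseries Third part.}
By \eqref{eq:local}, the value of $P_{u,L}-P_{u,L-1}$ at $v^2$ is $O(W\sqrt{\beta/m}\,(1+L)2^{-L})$ for $|v-u|\le\kappa\sigma_{L-1}$. Moreover $\delta/\sigma_{L-1}\le\eta(1+j/L)$. For small $\eta$, passing to $\zeta$ by Lemma~\ref{lem:growth} costs a factor of at most $e^{L/5+j}$. The sum over $L$ converges, and \eqref{eq:osc} follows.

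Now let $|z-x|\le2s_j(x)=2\delta(u+\delta)$, and let $\zeta$ be a square root of $z$ with $\operatorname{Re}\zeta\ge0$. Then $|z-x|\ge|\zeta-u|\max\{u,|\zeta-u|\}$, which forces $|\zeta-u|\le3\delta$. So \eqref{eq:osc} bounds $f$ minus a constant on this disc. Cauchy's estimate gives (ii).
\end{proof}

\section{Conclusion}

The sample complexity of every bounded Borel additive functional, of a quantum state or of a discrete distribution, is determined by the local polynomial approximation errors in Definition~\ref{def:psi}. The estimator \eqref{eq:est} attains it for all $\phi$. The characterization allows universal factors in both the accuracy and the sample size, and we have not optimized them. Our quantum estimator measures all copies jointly. A corresponding formula for measurements on single copies remains to be found.

\appendix[Proofs of the Corollaries]

For dense $t$ we have $m=\min\{k,1/x\}$ and $\sigma_L^2\le1/(4k)$. Hence $w\asymp1/m$ on $I_L(x)$, which proves \eqref{eq:dense}. Also $|I_L(x)|\lesssim\sigma_L/\sqrt m$.

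We use two classical results \cite{DL,Timan}. Jackson's theorem gives $E_L(\phi,I)\lesssim(|I|/(L+1))^\alpha$ for functions that are $\alpha$-H\"older with constant $O(1)$. Bernstein's theorem gives $E_L(|y|^a,[-1,1])\asymp(L+1)^{-a}$ for fixed $0<a<2$. Because of the factor $2^L$ in \eqref{eq:dense}, a bound on $E_L$ that varies polynomially in $L+1$ needs to be evaluated only at $L=\ell$. The rates below change by a bounded factor when $t$ does, so Theorem~\ref{thm:main} converts them into risks.

\begin{proof}[Proof of Corollary~\ref{cor:holder}]
By Jackson's theorem, the terms of \eqref{eq:dense} at $x$ are
\[
\lesssim m\Big(\frac{\sigma_\ell}{\sqrt m\,(\ell+1)}\Big)^\alpha .
\]
Up to constants this is largest at $m=k$. There it equals $k^{1-\alpha/2}(t\ln k)^{-\alpha/2}$ in the classical model and $k(t\ln^2k)^{-\alpha/2}$ in the quantum model.

For $|y-1/k|^\alpha$, take $x=1/k$ and $L=\ell\ge1$, so that the affine normalization has no effect. The interval $I_\ell(1/k)$ contains an interval centered at $1/k$ of length $\gtrsim\sigma_\ell/\sqrt k$. Bernstein's theorem gives the matching lower bound.
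\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:div}]
The sign of $\phi''$ is constant near $0$. Hence $\phi=c'(x^\alpha-x)+\phi_0$, where $c'\ne0$ and $\phi_0''$ is bounded. For $\phi_0$, the terms of \eqref{eq:dense} are $O(\sqrt{m/\beta}\,|I_0|)$ when $L=0$ and $O(m|I_L|^2)$ when $L\ge1$. Both are $O(t^{-1/2})$. The modulus $\Psi$ is a seminorm in $\phi$, and $\Psi(t)\gtrsim\|\phi\|_\infty t^{-1/2}$ by Theorem~\ref{thm:upper} and Lemma~\ref{lem:two}(b). It therefore suffices to treat $\phi(x)=x^\alpha-x$.

For $L\ge1$ we claim that
\[
E_L(\phi,I_L(x))\lesssim\big(\sigma_L/(L+1)\big)^{2\alpha}.
\]
If $\sqrt x\le10\sigma_L$, then $I_L(x)\subset[0,121\sigma_L^2]$, and Bernstein's theorem applies after the substitution $y=v^2$. Otherwise, Taylor expansion at $x$ gives an error $\lesssim x^\alpha(3\sigma_L/\sqrt x)^{L+1}\lesssim\sigma_L^{2\alpha}(0.3)^L$. This proves the claim. So the terms with $L\ge1$ are
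\[
\lesssim k(t\ln k)^{-\alpha}\ \text{ (classical)},\qquad\lesssim k^{1+\alpha}(t\ln^2k)^{-\alpha}\ \text{ (quantum)}.
\]
By Bernstein's theorem, the term with $x=0$ and $L=\ell$ attains these bounds.

For $L=0$, the oscillation of $\phi$ on $I_0(x)$ is $\lesssim\sigma_0(\sqrt x+\sigma_0)^{2\alpha-1}$. If $\alpha\le1/2$, this is at most $\sigma_0^{2\alpha}$, which the preceding bound covers. If $\alpha>1/2$, the corresponding term is $\lesssim k^{1-\alpha}/\sqrt t$. Conversely, for every $\alpha$ and large $k$, the term with $x=1/k$ and $L=0$ is $\gtrsim k^{1-\alpha}/\sqrt t$. For bounded $k$, the same lower bound follows from $\Psi(t)\gtrsim t^{-1/2}$.

This proves the rates for dense $n$. At the smallest dense $n$ both rates are $\gtrsim1$, and $R^*$ is nonincreasing in $n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{LNS} O. Lepski, A. Nemirovski, and V. Spokoiny, ``On estimation of the $L_r$ norm of a regression function,'' \emph{Probab. Theory Related Fields}, vol. 113, 1999.
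\bibitem{CL} T. T. Cai and M. G. Low, ``Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional,'' \emph{Ann. Statist.}, vol. 39, 2011.
\bibitem{JVHW} J. Jiao, K. Venkat, Y. Han, and T. Weissman, ``Minimax estimation of functionals of discrete distributions,'' \emph{IEEE Trans. Inf. Theory}, vol. 61, 2015.
\bibitem{WY} Y. Wu and P. Yang, ``Minimax rates of entropy estimation on large alphabets via best polynomial approximation,'' \emph{IEEE Trans. Inf. Theory}, vol. 62, 2016.
\bibitem{FS} K. Fukuchi and J. Sakuma, ``Minimax optimal additive functional estimation with discrete distribution,'' arXiv:1812.00001, 2018.
\bibitem{VV} G. Valiant and P. Valiant, ``The power of linear estimators,'' in \emph{Proc. FOCS}, 2011.
\bibitem{PW} Y. Polyanskiy and Y. Wu, ``Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens,'' arXiv:1902.05616, 2019.
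\bibitem{HJW} Y. Han, J. Jiao, and T. Weissman, ``Local moment matching: A unified methodology for symmetric functional estimation and distribution estimation under Wasserstein distance,'' in \emph{Proc. COLT}, 2018.
\bibitem{HO} Y. Hao and A. Orlitsky, ``Unified sample-optimal property estimation in near-linear time,'' in \emph{Proc. NeurIPS}, 2019.
\bibitem{CC} O. Collier and L. Comminges, ``Minimax optimal estimators for general additive functional estimation,'' arXiv:1908.11070, 2019.
\bibitem{OW} R. O'Donnell and J. Wright, ``Quantum spectrum testing,'' in \emph{Proc. STOC}, 2015.
\bibitem{AISW} J. Acharya, I. Issa, N. V. Shende, and A. B. Wagner, ``Estimating quantum entropy,'' \emph{IEEE J. Sel. Areas Inf. Theory}, vol. 1, 2020.
\bibitem{PSTW} A. Pelecanos, J. Spilecki, E. Tang, and J. Wright, ``The Keyl--Werner algorithm is not optimal for spectrum estimation,'' arXiv:2607.27117, 2026.
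\bibitem{FOW} M. Fanizza, R. O'Donnell, and C. Wadhwa, ``Spectrum estimation is almost as hard as tomography,'' arXiv:2607.29680, 2026.
\bibitem{CGW} Z. Chen, M. Gao, and Q. Wang, ``Optimal von Neumann entropy estimation,'' arXiv:2608.11151, 2026.
\bibitem{CW} K. Chen and Q. Wang, ``Nearly sample-optimal estimators for quantum R\'enyi and Tsallis entropies,'' arXiv:2608.18070, 2026.
\bibitem{BST} A. Bakshi, A. V. Singh, and X. Tan, ``Optimal spectrum estimation,'' arXiv:2609.30171, 2026.
\bibitem{Wang} Q. Wang, ``A unified complexity framework for quantum property testing,'' arXiv:2608.02600, 2026.
\bibitem{GB} M. Gu\c{t}\u{a} and C. Butucea, ``Quantum U-statistics,'' arXiv:1004.2452, 2010.
\bibitem{OW2} R. O'Donnell and J. Wright, ``Efficient quantum tomography II,'' in \emph{Proc. STOC}, 2017.
\bibitem{DL} R. A. DeVore and G. G. Lorentz, \emph{Constructive Approximation}. Springer, 1993.
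\bibitem{Timan} A. F. Timan, \emph{Theory of Approximation of Functions of a Real Variable}. Pergamon, 1963.
\end{thebibliography}
\end{document}
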